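\documentclass[a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\Pl}{Pl}
\DeclareMathOperator{\Length}{Length}
\DeclareMathOperator{\supp}{supp}

\title{\textbf{The Number of Nodal Components\\ and the Constant in Pleijel's Theorem}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By Pleijel's theorem, the $k$th Dirichlet eigenfunction of a planar domain has at most $(0.691\ldots+o(1))k$ nodal domains. Polterovich conjectured that the constant can be lowered to $2/\pi=0.636\ldots$. We prove that on every $C^1$, convex or polygonal domain the number of nodal components is at most $(1/j+o(1))k$, where $j$ is the first zero of the Bessel function $J_0$ and $1/j=0.415\ldots$. The number of nodal domains obeys the same bound, up to half the number of singular points of the nodal set. In particular, Polterovich's conjecture holds for generic domains, with $0.416$ in place of $2/\pi$. In every dimension $d\ge3$ we identify the best constant in Pleijel's theorem for arbitrary bounded domains: it is the constant of the optimal spectral partition problem. It is larger than the value for boxes, and within a factor $44d$ of the classical bound.
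\end{abstract}

\section{Introduction and presentation of the results}

\subsection{Eigenfunctions and their nodal counts}

Let $\Omega\subset\R^d$ be a bounded domain (a connected open set). Let $f_1,f_2,\ldots$ be an orthonormal basis of real Dirichlet eigenfunctions:
\[
\Delta f_k+\lambda_k^2f_k=0,\qquad f_k\in H_0^1(\Omega),\qquad 0<\lambda_1\le\lambda_2\le\cdots.
\]
Weyl's law, which holds for any bounded open set, reads $k\sim(2\pi)^{-d}\omega_d|\Omega|\lambda_k^d$. Here $\omega_d$ is the volume of the unit ball.

We write $Z(f)$ for the set of zeroes of $f$ in $\Omega$. Its connected components are the \emph{nodal components}, and those of $\Omega\setminus Z(f)$ are the \emph{nodal domains}. Their numbers are denoted by $N(f)$ and $D(f)$, respectively. When $d=2$, we let $S(f)$ be the number of singular points of $Z(f)$, where a zero of order $m$ is counted $m-1$ times.

For random eigenfunctions on the sphere and on the torus, Nazarov and Sodin \cite{NS} and Rozenshein \cite{Ro} showed that $N(f)/\lambda^d$ is exponentially concentrated. These results describe typical eigenfunctions. Our subject is the extreme ones: \emph{How large can $N(f_k)$ and $D(f_k)$ be when $k$ is large?}

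\subsection{Pleijel's theorem and Polterovich's conjecture}

Courant's theorem states that $D(f_k)\le k$. Let $\Pl(\Omega)$ be the supremum, over all choices of the basis, of $\limsup_k D(f_k)/k$. By applying the Faber--Krahn inequality to each nodal domain, Pleijel \cite{Pl} (see \cite{BM} for $d\ge3$) proved that
\[
\Pl(\Omega)\le\gamma_d:=\frac{(2\pi)^d}{\omega_d^2\,j_{d/2-1}^d}.
\]
Here $j_\nu$ is the first positive zero of $J_\nu$. We abbreviate $j=j_0=2.4048\ldots$, so that $\gamma_2=4/j^2=0.6916\ldots$.

Bourgain \cite{Bou} and Steinerberger \cite{St} showed that $\gamma_2$ is not optimal, because discs do not tile the plane (see also \cite{Don}). Bourgain's gain is about $3\cdot10^{-9}$. A rectangle whose squared side ratio is irrational has $\Pl=2/\pi$ (cf.\ \cite{BGS}), and Polterovich \cite{Po} conjectured that
\[
\Pl(\Omega)\le2/\pi=0.6366\ldots
\]
for every sufficiently regular planar domain. The known bounds use only the fact that the nodal domains are disjoint and have first eigenvalue $\lambda_k^2$. The hexagonal tiling shows that no such argument can go below $0.67$; see \cite{HH}.

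\subsection{Main result: Polterovich's conjecture for generic domains}

We call a bounded Lipschitz domain in $\R^2$ \emph{regular} if it is of class $C^1$, convex, or a polygon.

\begin{thm}\label{thm:plane}
Let $\Omega\subset\R^2$ be regular. For any basis of Dirichlet eigenfunctions, as $k\to\infty$:
\begin{enumerate}
\item $D(f_k)+N(f_k)\le(2/j+o(1))\,k$.
\item $N(f_k)\le(1/j+o(1))\,k$.
\item $D(f_k)\le(1/j+o(1))\,k+\frac12S(f_k)$.
\end{enumerate}
\end{thm}

Fix a smooth bounded domain $\Omega_0$ and a large integer $r$. By a theorem of Uhlenbeck \cite{Uh}, for a residual set of $C^r$ embeddings $F\colon\overline{\Omega}_0\to\R^2$, zero is a regular value of every Dirichlet eigenfunction in $F(\Omega_0)$. This is the meaning of ``generic'' below. The third part of the theorem gives:

\begin{cor}\label{cor:generic}
A generic planar domain satisfies
\[
\Pl(\Omega)\le1/j=0.4158\ldots.
\]
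Moreover, Polterovich's conjecture holds for every regular domain whose eigenfunctions satisfy $S(f_k)\le0.44k$ for large $k$.
\end{cor}

\begin{rem}
We do not prove the conjecture for all regular domains. The remaining case is that of eigenfunctions with more than $0.44k$ singular points, which does occur on rectangles. Nor do we claim that $1/j$ is optimal. For comparison, $\sum_{i=1}^3\cos(\lambda\xi_i\cdot x)$, with unit vectors $\xi_i$ adding up to zero, has a nonsingular nodal set whose density of components corresponds to the constant $\sqrt3/(2\pi)=0.275\ldots$.
\end{rem}

The idea is to count by length instead of area. A closed nodal curve has length at least $2\pi j/\lambda$. A bounded wave of frequency $\lambda$ has at most $\lambda/\pi$ zeroes per unit length on almost every line, hence nodal length at most $\lambda/2$ per unit area. Division gives the constant $1/j$. On a flat torus or a round sphere this is essentially the whole proof (for the length bound on the sphere, see \cite{Gi}). In \cite{NS,Ro}, estimates of this kind serve to discard long components. Here we keep the constants and apply them to the short ones.

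On a general domain the length bound is not available, since eigenfunctions can oscillate faster where they are exponentially small. The model is
\[
\e^{\lambda ax_1}\cos\bigl(\lambda\sqrt{1+a^2}\,x_2\bigr).
\]
Most of our work goes into showing that near almost every point, either the length bound holds or the nodal count is negligible. The use of Jensen's and Crofton's formulas for nodal sets goes back to Donnelly and Fefferman \cite{DF}. Limits of $\lambda^{-1}\log|f|$ were studied by Zelditch \cite{Ze} in the ergodic case.

\subsection{The best constant in dimensions $d\ge3$}

Let $\Lambda(G)$ be the first Dirichlet eigenvalue of an open set $G$. For a cube $Q\subset\R^d$, let $m(Q)$ be the largest number of disjoint open sets $G\subset Q$ with $\Lambda(G)<1$. Define
\[
p_d:=\sup_Q\frac{m(Q)}{|Q|},\qquad\gamma_d^*:=\frac{(2\pi)^d}{\omega_d}\,p_d.
\]
Thus $\gamma_d^*$ is the best bound on $\Pl$ that can be obtained by treating the nodal domains as an arbitrary partition. The largest value coming from product eigenfunctions on boxes is $\beta_d:=2^d\omega_d^{-1}d^{-d/2}$, the analogue of $\beta_2=2/\pi$; see \cite{HP,Bob}.

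\begin{thm}\label{thm:space}
Let $d\ge3$.
\begin{enumerate}
\item The supremum of $\Pl(\Omega)$ over all bounded domains $\Omega\subset\R^d$ equals $\gamma_d^*$.
\item $\max\bigl\{1.06^{\lfloor d/2\rfloor}\beta_d,\ \gamma_d/(44d)\bigr\}\le\gamma_d^*\le\gamma_d$.
\end{enumerate}
\end{thm}

\begin{rem}
In particular, the analogue of Polterovich's conjecture fails for general bounded domains in each dimension $d\ge3$. As $d\to\infty$, we have $\gamma_d^{1/d}\to2/\e$ and $\beta_d^{1/d}\to\sqrt{2/(\pi\e)}$, so the correct exponential rate is Pleijel's. Our examples are irregular near one boundary point, and we make no claim about smooth domains when $d\ge3$. We also do not compute $\gamma_d^*$, which is an optimal partition problem.
\end{rem}

\subsection{Outline of the paper}

In Section \ref{sec:counting}, we bound nodal counts in a disc by the size of the nodal set.

In Section \ref{sec:growth}, we show that $\lambda_k^{-1}\log|f_k|$ is asymptotically affine near almost every point.

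Sections \ref{sec:plane} and \ref{sec:space} contain the proofs of Theorems \ref{thm:plane} and \ref{thm:space}. They are independent of each other.

Appendix \ref{sec:appendix} contains a lemma on logarithmic potentials and the estimates for $\gamma_d^*$.

\subsection{Notation}

The letter $C$ stands for a positive constant whose value may change, and $X\lesssim Y$ means $X\le CY$. Constants never depend on $k$. The closed $\delta$-neighborhood of a set $K$ is $K_{+\delta}$. A \emph{solution of frequency $\lambda$} is a real function $f\not\equiv0$ with $\Delta f+\lambda^2f=0$ in some domain $U$. No boundary condition is imposed.

\section{Counting nodal components by length}\label{sec:counting}

Let $f$ be a solution of frequency $\lambda$ in $U\subset\R^2$. We use two classical facts.
\begin{itemize}
\item Near a zero of order $m$, the set $Z=Z(f)$ consists of $m$ smooth arcs crossing transversally. Thus $Z$ is a locally finite graph whose vertices have positive even degree.
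\item If $G$ is a nodal domain with compact closure in $U$, then $\Lambda(G)=\lambda^2$. By the Faber--Krahn inequality, $|G|\ge\pi j^2/\lambda^2$. By comparison with a strip, every projection of $G$ to a line has length at least $\pi/\lambda$.
\end{itemize}

\begin{lem}\label{lem:graph}
Let $\mathcal Z$ be a family of nodal components, and $\mathcal D$ the family of nodal domains adjacent to them. Then $\#\mathcal Z\le\#\mathcal D+\dim H_1(U;\mathbb Z_2)$.
\end{lem}

\begin{proof}
We may take $\mathcal Z$ finite. Choose a base point in each domain. For each $\Gamma\in\mathcal Z$, join two base points by a path that meets $Z$ exactly once, transversally, at a regular point of $\Gamma$. These paths are the edges of a graph whose cycle space has dimension at least $\#\mathcal Z-\#\mathcal D$.

Each $\Gamma$ is a locally finite cycle mod $2$. Its intersection number with a cycle of the graph is the coefficient of the corresponding edge. Hence the cycle space injects into $H_1(U;\mathbb Z_2)$.
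\end{proof}

For $K\subset U$, let $M(f,K)$ be the number of nodal domains meeting $K$ plus the number of nodal components meeting $K$. For a unit vector $e$, put
\[
I_e(f,K):=\int_{e^\perp}\#\bigl(Z\cap K\cap(y+\R e)\bigr)\dd y.
\]
Then $I_e(f,K)\le\Length(Z\cap K)$. Crofton's formula says that $\Length(Z\cap K)$ is $\pi/2$ times the average of $I_e(f,K)$ over $e$.

\begin{prop}\label{prop:disc}
Let $B$ be an open disc with $\overline B\subset U$, and suppose $f$ has $n<\infty$ zeroes on $\partial B$. For any unit vector $e$,
\[
M(f,B)\le\min\left\{\frac{\lambda\Length(Z\cap B)}{\pi j},\ \frac{2\lambda I_e(f,B)}{\pi},\ \frac{2\lambda^2|B|}{\pi j^2}\right\}+C(n+1),
\]
where $C$ is absolute.
\end{prop}

\begin{proof}
At most $n$ components and $n+1$ domains meet $\partial B$. It remains to count the domains and components contained in $B$. Each such component is a finite graph containing a cycle, so it encloses a nodal domain.

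For any one of these domains or components $X$, let $\partial_oX$ be the boundary of the unbounded component of $\R^2\setminus\overline X$. It lies in $Z\cap\overline B$ and bounds a region of area at least $\pi j^2/\lambda^2$. By the isoperimetric inequality,
\begin{equation}\label{eq:outer}
\Length(\partial_oX)\ge2\pi j/\lambda.
\end{equation}

We claim that a regular point $x\in Z$ lies on at most two of the sets $\partial_oX$. There are three candidates for $X$: the component $\Gamma$ containing $x$, and the two domains adjacent to $x$. Suppose that $\Gamma\subset B$ and $x\in\partial_o\Gamma$. The set $\Gamma$ is connected and has a neighborhood free of other zeroes. So it has a connected outer collar, which lies in a single nodal domain $G$. This domain is adjacent to $x$ and contains a Jordan curve surrounding $\Gamma$. Therefore $x\notin\partial_oG$, proving the claim. Summing (\ref{eq:outer}) over $X$ gives the first bound.

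For the second, note that each $X$ projects onto a set of length at least $\pi/\lambda$ in $e^\perp$. A line with $q$ zeroes in $\overline B$ meets at most $q$ of our domains and at most $q$ of our components. Now integrate over the lines parallel to $e$.

The third bound follows from the Faber--Krahn inequality and Lemma \ref{lem:graph}, applied in $B$.
\end{proof}

\section{Solutions of moderate growth}\label{sec:growth}

\subsection{Compactness of the logarithms}

\begin{defn}
Let $f_k$ be solutions in $U\subset\R^2$ of frequencies $\lambda_k\to\infty$. The sequence has \emph{moderate growth} if for every closed disc $B\subset U$,
\[
\Bigl|\log\max_B|f_k|\Bigr|=O(\lambda_k).
\]
For such a sequence we write $u_k:=\lambda_k^{-1}\log|f_k|$.
\end{defn}

We need two standard estimates. First, there is an absolute constant $A\ge1$ such that any solution of frequency $\lambda$ in $B(x,Ar)$ extends holomorphically to the ball of radius $r$ about $x$ in $\mathbb C^2$, where
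\begin{equation}\label{eq:extension}
|f|\le A\e^{A\lambda r}\sup_{B(x,Ar)}|f|.
\end{equation}
This follows from the Poisson formula for the harmonic function $f(x)\e^{\lambda s}$ of three variables.

Second, let $F$ be holomorphic with $|F|\le1$ in $\{|z|<8\}$, and let $\max_{[-1,1]}|F|=\e^{-m}$. By Jensen's formula and Harnack's inequality, $F$ has at most $Cm$ zeroes $z_i$ in $\{|z|<3\}$, and
\begin{equation}\label{eq:factor}
\log|F(z)|=\sum_i\log|z-z_i|+h(z),\qquad|z|\le2,
\end{equation}
where $h$ is harmonic and $|h|\le Cm$.

Recall that $w$ is \emph{approximately differentiable} at $x_0\in\R^d$ if there is an affine function $\ell$ with $\ell(x_0)=w(x_0)$ such that, for each $\eps>0$,
\[
\bigl|\{x\in B(x_0,r):|w(x)-\ell(x)|>\eps r\}\bigr|=o(r^d)\qquad(r\to0).
\]

\begin{prop}\label{prop:compact}
Suppose that $(f_k)$ has moderate growth.
\begin{enumerate}
\item $\Length(Z(f_k)\cap K)=O(\lambda_k)$ for every compact $K\subset U$.
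\item The sequence $(u_k)$ is precompact in $L^1_{\mathrm{loc}}(U)$.
\item Each limit point of $(u_k)$ is approximately differentiable almost everywhere.
\end{enumerate}
\end{prop}

The first part is the bound of \cite{DF}. For the third we use the following lemma, whose proof is in Appendix \ref{sec:appendix}.

\begin{lem}\label{lem:potential}
Let $\sigma$ be a finite positive measure with compact support in $\mathbb C$. Then $x\mapsto\int\log|x-z|\dd\sigma(z)$ is approximately differentiable almost everywhere on $\R$.
\end{lem}

\begin{proof}[Proof of Proposition \ref{prop:compact}]
All three statements are local. By (\ref{eq:extension}), after rescaling and multiplying $f_k$ by $\e^{-C\lambda_k}$, we may work on the square $[-1,1]^2$ and assume that $|f_k|\le1$ in the complex ball of radius $10$.

Let $m_k(y):=\min_{|x|\le1}|u_k(x,y)|$. By (\ref{eq:factor}), whenever $m_k(y)$ is finite,
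\begin{equation}\label{eq:line}
u_k(x,y)=\int\log|x-z|\dd\sigma_{k,y}(z)+h_{k,y}(x).
\end{equation}
Here $\sigma_{k,y}$ gives mass $1/\lambda_k$ to each zero. Its total mass and $\max_{|z|\le2}|h_{k,y}|$ are both $\lesssim m_k(y)$. In particular, $\int_{-1}^1|u_k(x,y)|\dd x\lesssim m_k(y)$. The same holds on vertical segments.

By moderate growth, the square contains a point $(x_k,y_k)$ at which $|u_k|\le C$. Using the vertical segment through it, we get
\[
\int_{-1}^1m_k(y)\dd y\le\int_{-1}^1|u_k(x_k,y)|\dd y\lesssim1.
\]
Consequently $(u_k)$ is bounded in $L^1$, and $I_e=O(\lambda_k)$ on the square for both coordinate directions. The length is at most the sum of these two quantities, which proves the first part.

By (\ref{eq:line}), a translation by a small $t>0$ in a coordinate direction changes $u_k$ by $O(t\log(1/t))$ in $L^1$. The second part follows from the Riesz--Kolmogorov criterion.

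Finally, let $w$ be a limit point. Along a subsequence, $u_k\to w$ in $L^1$ on almost every horizontal segment. On such a segment $m_k(y)$ is bounded. The map $z\mapsto\log|\cdot-z|$ is continuous into $L^1[-1,1]$, so we may pass to a subsequential limit in (\ref{eq:line}). Thus $w(\cdot,y)$ agrees almost everywhere with a logarithmic potential plus a smooth function.

By Lemma \ref{lem:potential}, and the same argument on vertical segments, $w$ has approximate partial derivatives almost everywhere. A measurable function with this property is approximately differentiable almost everywhere, by Stepanov's theorem \cite[3.1.4]{Fed}.
\end{proof}

\subsection{From approximate differentiability to a uniform bound}

\begin{prop}\label{prop:uniform}
Suppose that $(f_k)$ has moderate growth and $u_k\to w$ in $L^1_{\mathrm{loc}}$. Let $w$ be approximately differentiable at $x_0$, with affine approximation $\ell$. Then
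\[
E(r):=\limsup_{k\to\infty}\ \sup_{B(x_0,r)}(u_k-\ell)_+=o(r)\qquad(r\to0).
\]
\end{prop}

\begin{proof}
Constants in this proof may depend on $\nabla\ell$. Fix a small $\eps>0$. If $r\le r_0(\eps)$ and $k$ is large depending on $r$, the set
\[
X:=\{x\in B(x_0,3r):u_k(x)-\ell(x)>\eps r\}
\]
has area at most $\eps^2r^2$. Let $y\in B(x_0,r)$. By integration in polar coordinates about $y$, some line $y+\R e$ meets $X$ in a set of length $\lesssim\eps r$. Consider the subharmonic function
\[
v(z):=\lambda_k^{-1}\log|f_k(y+ze)|-\ell\bigl(y+(\operatorname{Re}z)e\bigr),\qquad|z|<2r.
\]
By (\ref{eq:extension}), for large $k$ we have $v\le H:=E(3Ar)+Cr$, uniformly in $y$. Also, $v\le\eps r$ on the real diameter, apart from a set of length $\lesssim\eps r$.

Let $|z|=\eps^{1/2}r$ and $|\operatorname{Im}z|\ge\eps^{3/4}r$. In the half-disc containing $z$, the circular arc has harmonic measure $O(\eps^{1/2})$ at $z$. The exceptional part of the diameter has harmonic measure $O(\eps^{1/4})$. Hence $v(z)\le\eps r+C\eps^{1/4}H$.

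The other points of the circle $|z|=\eps^{1/2}r$ form a proportion $O(\eps^{1/4})$ of it. By the sub-mean value inequality, a bound of the same form holds for $v(0)=u_k(y)-\ell(y)$. We conclude that
\[
\frac{E(r)}r\le C\eps^{1/4}\left(1+\frac{E(3Ar)}{3Ar}\right),\qquad r\le r_0(\eps).
\]
The function $E$ is finite and nondecreasing for small radii. When $C\eps^{1/4}\le\frac12$, iteration gives $\limsup_{r\to0}E(r)/r\le2C\eps^{1/4}$. Now let $\eps\to0$.
\end{proof}

\section{Proof of Theorem \ref{thm:plane}}\label{sec:plane}

The theorem will follow from a local statement.

\begin{prop}\label{prop:local}
If $(f_k)$ has moderate growth in $U\subset\R^2$ and $K\subset U$ is compact, then
\[
\limsup_{k\to\infty}\frac{M(f_k,K)}{\lambda_k^2}\le\frac{|K|}{2\pi j}.
\]
\end{prop}

\subsection{A local Bernstein inequality}

For $a\in\R^2$ and a unit vector $e$, define
\[
\Sigma_a:=\{\xi\in\R^2:|\xi|^2=1+|a|^2,\ a\cdot\xi=0\},\qquad b(a,e):=\max_{\xi\in\Sigma_a}|\xi\cdot e|.
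\]
The alternative described in the introduction comes from the two values
\begin{equation}\label{eq:alternative}
b(0,e)=1\ \text{ for all }e,\qquad b(a,a/|a|)=0\ \text{ for }a\ne0.
\end{equation}

\begin{lem}\label{lem:bernstein}
Let $b>b(a,e)$. There are $C,\rho>0$ with the following property. Let $m\ge1$, let $f$ be a solution of frequency $\lambda$ near $\overline B(x_0,m\rho/\lambda)$, and put $\psi(x)=\e^{-\lambda a\cdot x}f(x)$. Then
\[
|\partial_e^m\psi(x_0)|\le C(b\lambda)^m\max_{\overline B(x_0,m\rho/\lambda)}|\psi|.
\]
\end{lem}

\begin{proof}
By scaling, take $\lambda=1$. Then $P\psi=0$, where $P=\Delta+2a\cdot\nabla+|a|^2+1$. The set of real zeroes of its symbol $p(\xi)$ is $\Sigma_a$. We will represent $\partial_e$, acting on solutions, by a convolution of spectral radius less than $b$.

Choose a radial $\varphi\in C_c^\infty(\R^2)$ with $\int\varphi(y)J_0(|y|)\dd y=1$. The mean value property gives $f=\varphi*f$. Hence $\psi=\kappa_0*\psi$, where $\kappa_0(y)=\e^{-a\cdot y}\varphi(y)$. Applied to exponentials, this identity shows that $\widehat\kappa_0=1$ on $\Sigma_a$.

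Fix $b(a,e)<b'<b''<b$. Choose a cutoff $0\le\theta\le1$ in $C_c^\infty$, equal to $1$ near $\Sigma_a$, on whose support $|(\xi\cdot e)\widehat\kappa_0|\le b'$. The function
\[
\widehat q_0:=\frac{(1-\theta)\,\mathrm i(\xi\cdot e)\,\widehat\kappa_0}{p}
\]
is a Schwartz function. Approximate $q_0$ by $q\in C_c^\infty$ in the Schwartz topology, so closely that
\[
\kappa:=\partial_e\kappa_0-Pq\qquad\text{satisfies}\qquad\sup|\widehat\kappa|\le b''.
\]
Let the supports of $\kappa_0$ and $q$ lie in $B(0,\rho)$. Since $P\psi=0$, we have $\kappa*\psi=\partial_e\psi$. The derivatives of $\psi$ solve the same equation, so $\partial_e^m\psi(x_0)=(\kappa^{*m}*\psi)(x_0)$.

The function $\kappa^{*m}$ is supported in $B(0,m\rho)$. By the Cauchy--Schwarz inequality and Plancherel's theorem,
\[
\|\kappa^{*m}\|_1\lesssim m\|\kappa^{*m}\|_2\le m(b'')^{m-1}\|\kappa\|_2\lesssim b^m.\qedhere
\]
\end{proof}

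\subsection{The case of an affine limit}

\begin{lem}\label{lem:affine}
Let $f_k$ be solutions of frequencies $\lambda_k\to\infty$, on domains that contain any given disc for large $k$. Suppose that $u_k\to a\cdot x$ in $L^1_{\mathrm{loc}}$, and that $u_k\le a\cdot x+o(1)$ uniformly on compact sets. Then, for every disc $B$,
\[
\limsup_{k\to\infty}\frac{M(f_k,B)}{\lambda_k^2}\le
\begin{cases}|B|/(2\pi j)&\text{if }a=0,\\0&\text{if }a\ne0.\end{cases}
\]
\end{lem}

\begin{proof}
We first show that for every unit vector $e$,
\begin{equation}\label{eq:density}
\limsup_{k\to\infty}\frac{I_e(f_k,B)}{\lambda_k}\le\frac{b(a,e)}\pi|B|.
\end{equation}
Fix $b>b(a,e)$, and put $\psi_k=\e^{-\lambda_ka\cdot x}f_k$. For $x\in B_{+2}$, expand $\psi_k(x+\mathrm ite)$ in powers of the real variable $t$.

By Lemma \ref{lem:bernstein}, the terms of degree at most $\lambda_k$ contribute at most $\e^{\lambda_k(b|t|+o(1))}$. By (\ref{eq:extension}) and Cauchy's estimates, every coefficient is at most $\e^{C\lambda_k}$. So the other terms contribute at most $2$ when $|t|\le\tau$, for any fixed $\tau\le\min\{\e^{-C},\frac12\}$. Therefore
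\[
\log|\psi_k(x+ze)|\le\lambda_k\bigl(b|\operatorname{Im}z|+o(1)\bigr),\qquad x\in B_{+\tau},\ |z|\le\tau.
\]
The mean of $|\operatorname{Im}z|$ over $|z|=\tau$ is $2\tau/\pi$. Jensen's formula, with the nonreal zeroes omitted, gives
\[
\sum_{t\in(-\tau,\tau):\ f_k(x+te)=0}\log\frac\tau{|t|}\le\frac{2b\tau}\pi\lambda_k+o(\lambda_k)-\log|\psi_k(x)|.
\]
Integrate this over $x\in B_{+\tau}$. Since $\int_{-\tau}^\tau\log(\tau/|t|)\dd t=2\tau$, the left side contributes at least $2\tau I_e(f_k,B)$. The last term on the right contributes $o(\lambda_k)$. Letting $k\to\infty$, then $\tau\to0$, and then $b\downarrow b(a,e)$, we obtain (\ref{eq:density}).

Now fix $\delta>0$. The sequence has moderate growth, so its nodal length in $B_{+\delta}$ is $O(\lambda_k)$. By the coarea inequality, there are concentric discs $B\subset B_k\subset B_{+\delta}$ such that $f_k$ has $O(\lambda_k)$ zeroes on $\partial B_k$.

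If $a=0$, then (\ref{eq:alternative}), (\ref{eq:density}) and Crofton's formula give
\[
\Length(Z(f_k)\cap B_{+\delta})\le\bigl(\tfrac12+o(1)\bigr)\lambda_k|B_{+\delta}|.
\]
Here we used Fatou's lemma, which applies because $I_e/\lambda_k$ is bounded uniformly in $e$. The first bound in Proposition \ref{prop:disc}, applied to $B_k$, gives the claim as $\delta\to0$.

If $a\ne0$, take $e=a/|a|$. Then $I_e(f_k,B_{+\delta})=o(\lambda_k)$, and we use the second bound instead.
\end{proof}

\subsection{Proof of Proposition \ref{prop:local}}

In each nodal domain and each nodal component of $f_k$ that meets $K$, mark one point of $K$. Let $\nu_k$ give mass $\lambda_k^{-2}$ to every marked point, so that its total mass is $\lambda_k^{-2}M(f_k,K)$.

Choosing circles with $O(\lambda_k)$ zeroes as above, and using the third bound in Proposition \ref{prop:disc}, we get
\[
\limsup_k\nu_k(B)\le\frac{2|B|}{\pi j^2}
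\]
for every disc with closure in $U$. Pass to a subsequence along which the upper limit in the proposition is attained, $\nu_k\to\nu$ weakly, and $u_k\to w$ in $L^1_{\mathrm{loc}}$. The measure $\nu$ is supported on $K$ and has a bounded density $\vartheta$. We must show that $\vartheta\le1/(2\pi j)$ almost everywhere.

By Proposition \ref{prop:compact}, almost every $x_0$ is both a Lebesgue point of $\vartheta$ and a point of approximate differentiability of $w$. Fix such a point, and let $a$ be the approximate gradient there. For $r_n\to0$ and $k_n\to\infty$, consider
\[
\tilde f_n(x):=\e^{-\lambda_{k_n}w(x_0)}f_{k_n}(x_0+r_nx),\qquad\tilde\lambda_n:=r_n\lambda_{k_n}.
\]
This is a solution of frequency $\tilde\lambda_n$, and its normalized logarithm is
\[
\tilde u_n(x)=\frac{u_{k_n}(x_0+r_nx)-w(x_0)}{r_n}.
\]
Choose first $r_n$ small and then $k_n$ large. By Proposition \ref{prop:uniform} and the choice of $x_0$, we can arrange that:
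\begin{itemize}
\item $\tilde\lambda_n\ge n$, and $\tilde u_n\le a\cdot x+1/n$ on $B(0,n)$;
\item $|\tilde u_n-a\cdot x|\le1/n$ on $B(0,n)$, outside a set of area $1/n$;
\item $\nu_{k_n}(B(x_0,r_n))\ge(\pi\vartheta(x_0)-1/n)\,r_n^2$.
\end{itemize}
By the first two properties, $(\tilde f_n)$ has moderate growth. Proposition \ref{prop:compact} then upgrades the convergence $\tilde u_n\to a\cdot x$ in measure to convergence in $L^1_{\mathrm{loc}}$. The third property and Lemma \ref{lem:affine} give
\[
\pi\vartheta(x_0)\le\limsup_{n\to\infty}\frac{M(\tilde f_n,B(0,1))}{\tilde\lambda_n^2}\le\frac{\pi}{2\pi j},
\]
as required. \qed

\subsection{The boundary layer and the end of the proof}

Let $\Omega$ be regular. For every disc $B$ with closure in $\Omega$, normalized Dirichlet eigenfunctions satisfy
\[
\|f_k\|_{L^2(B)}\ge\e^{-C\lambda_k},\qquad C=C(\Omega,B).
\]
This is a special case of the Lebeau--Robbiano spectral inequality. It is proved in \cite{AEWZ} for locally star-shaped Lipschitz domains, a class that contains the regular ones. Interior elliptic estimates give a polynomial upper bound for $\max_B|f_k|$. Thus $(f_k)$ has moderate growth.

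Fix $\eps>0$ and a smooth domain $P$ with closure in $\Omega$ and $|\Omega\setminus P|<\eps$. Take $\delta>0$ so small that $P_{+\delta}\subset\Omega$ and the sets $P_{+t}$, $0\le t\le\delta$, are smooth and diffeomorphic to each other. By Proposition \ref{prop:compact} and the coarea inequality, for each $k$ one of these sets, call it $P_k$, has $O(\lambda_k)$ zeroes of $f_k$ on its boundary. In particular, only $O(\lambda_k)$ nodal domains meet $\partial P_k$.

By the Faber--Krahn inequality, at most $\eps\lambda_k^2$ nodal domains are disjoint from $P_k$. If a nodal component is disjoint from $P_k$, then each domain adjacent to it either is disjoint from $P_k$ or meets $\partial P_k$. By Lemma \ref{lem:graph}, there are at most $\eps\lambda_k^2+O(\lambda_k)$ such components. Proposition \ref{prop:local}, with $K=P_{+\delta}$, now gives
\[
D(f_k)+N(f_k)\le\left(\frac{|\Omega|}{2\pi j}+2\eps+o(1)\right)\lambda_k^2.
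\]
Since $\eps$ is arbitrary and $k\sim|\Omega|\lambda_k^2/(4\pi)$, this proves the first part of the theorem. The second part follows because $N(f_k)\le D(f_k)+O(1)$, again by Lemma \ref{lem:graph}.

For the third part, consider the plane graph $(Z(f_k)\cap P_k)\cup\partial P_k$. By Euler's formula, its number of bounded faces is its number of components plus $\sum_v(\frac12\deg v-1)$. It has at most $N(f_k)+O(1)$ components, and the sum is at most $S(f_k)+O(\lambda_k)$. Each nodal domain contained in $P_k$ is a bounded face. Therefore
\[
D(f_k)\le N(f_k)+S(f_k)+\eps\lambda_k^2+O(\lambda_k).
\]
Adding this to the first part and letting $\eps\to0$ completes the proof. \qed

\begin{rem}
Normalized eigenfunctions on $\R^2/\mathbb Z^2$ also have moderate growth \cite{DF}, and Lemma \ref{lem:graph} holds on the torus. So in the two-dimensional setting of \cite{Ro}, where $\lambda=2\pi L$, every eigenfunction satisfies $N(f)\le(\pi/j+o(1))L^2$.
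\end{rem}

\section{Proof of Theorem \ref{thm:space}}\label{sec:space}

We prove the first part here. The second part is proved in Appendix \ref{sec:appendix}.

\subsection{The upper bound}

This is a standard localization argument (cf.\ \cite{BM,HH}). Fix $\eps>0$. Take finitely many disjoint closed cubes in $\Omega$ that cover all of it but a set of volume $\eps$. Enlarge them slightly to open cubes $Q_i$, $i\ge1$, of total volume at most $|\Omega|$. Choose smooth functions with $\sum_{i\ge0}\chi_i^2=1$, such that $\chi_i$ is supported in $Q_i$ for $i\ge1$ and $\chi_0$ vanishes on the closed cubes.

For a nodal domain $G$ of $f_k$, we have
\[
\sum_i\int_G|\nabla(\chi_if_k)|^2<(\lambda_k^2+C)\sum_i\int_G(\chi_if_k)^2.
\]
Hence $\Lambda(G\cap\{\chi_i\ne0\})<\lambda_k^2+C$ for some $i$. We count the domains with $i\ge1$ using the definition of $p_d$, and those with $i=0$ using the Faber--Krahn inequality. This gives
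\[
D(f_k)\le(\lambda_k^2+C)^{d/2}\bigl(p_d|\Omega|+O(\eps)\bigr).
\]
By Weyl's law, $\Pl(\Omega)\le\gamma_d^*$.

\subsection{Tools used for the lower bound}

We will construct eigenfunctions that are driven by two small rooms attached to a cube. What leaks into the cube will be a prescribed solution, with one nodal domain in each cell of an almost optimal partition.

The first tool is the Runge property of Lax \cite{Lax}. Its use for prescribing nodal sets follows Enciso and Peralta-Salas \cite{EP}.

\begin{prop}\label{prop:runge}
Let $U$ be a bounded domain for which $\lambda^2$ is not a Dirichlet eigenvalue. Let $W$ be a flat, relatively open part of $\partial U$, with $U$ on one side of it. Let $K\subset U$ be compact, with $U\setminus K$ connected. Then any solution of frequency $\lambda$ near $K$ is a uniform limit on $K$ of solutions in $U$ with Dirichlet data $g\in C_c^\infty(W)$. We may take $g=g_+-g_-$, where $g_\pm\ge0$ are nonzero sums of finitely many bumps, and all the bumps are supported on disjoint closed balls of $W$.
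\end{prop}

\begin{proof}
Let $\mathcal P(x,y)$, $y\in W$, be the Poisson kernel of $\Delta+\lambda^2$ in $U$. Suppose a signed measure $\sigma$ on $K$ annihilates every $\mathcal P(\cdot,y)$. The Dirichlet solution of $(\Delta+\lambda^2)w=\sigma$ then has zero Cauchy data on $W$, so it vanishes on $U\setminus K$. It follows that $\int v\dd\sigma=\langle w,(\Delta+\lambda^2)v\rangle=0$ for every solution $v$ near $K$.

By the Hahn--Banach theorem, finite combinations of the functions $\mathcal P(\cdot,y)$ approximate $v$. Replace the point masses by narrow bumps. If one sign is missing, add a very small bump of that sign.
\end{proof}

The second tool is the theorem of Dal Maso and Malusa \cite{DM}, which replaces a nonnegative potential by small holes.

\begin{prop}\label{prop:holes}
Let $O\subset\R^d$ be bounded and open, and let $\mu$ be a positive Radon measure on $O$ that does not charge polar sets. Let $-\Delta+\mu$ be the operator with form $\int|\nabla u|^2+\int u^2\dd\mu$ on $H_0^1(O)\cap L^2(\mu)$. There are open sets $O_n$ whose Dirichlet resolvents converge to the resolvent of $-\Delta+\mu$. Each $O_n$ is obtained from $O$ by removing finitely many disjoint closed balls, at distance $o(1)$ from $\supp\mu$ and of radius $o(1)$.
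\end{prop}

Resolvents are always extended by zero. Since $H_0^1(O)$ embeds compactly in $L^2$, the convergence holds in operator norm. Simple eigenvalues and their eigenfunctions therefore converge as well.

\subsection{Turning a partition into a sign pattern}

\begin{defn}
A continuous function \emph{has $m$ islands} in an open set if that set contains disjoint compact sets $K_1,\ldots,K_m$ such that the function is negative on each $\partial K_i$ and positive at some point of each $K_i$.
\end{defn}

Such a function has at least $m$ nodal domains and at least $m$ nodal components. The property is preserved under perturbations that are uniformly small on $\bigcup K_i$.

\begin{lem}\label{lem:pattern}
For every $\eps>0$ there are an open cube $Q$, an integer $m\ge(p_d-\eps)|Q|$, and a compact set $K=K_1\cup\dots\cup K_m\subset Q$ with $Q\setminus K$ connected, such that some solution of frequency $1$ near $K$ has the islands $K_1,\ldots,K_m$.
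\end{lem}

\begin{proof}
Start with $m>(p_d-\eps)|Q|$ disjoint open sets $G_i\subset Q$ with $\Lambda(G_i)<1$. Shrinking them, we may assume that they are smooth and have disjoint closures in $Q$. The complement of their union has finitely many components, which we join by finitely many segments. Segments have zero capacity when $d\ge3$, so we can delete them from the $G_i$ without changing $\Lambda(G_i)$. Now $\R^d\setminus\bigcup G_i$ is connected.

Shrink once more to smooth, relatively compact subsets with first eigenvalue less than $1$. Then fill in the bounded components of the complement of their union. These components lie in $\bigcup G_i$. We get smooth sets $G_i'$ with disjoint closures and $\Lambda(G_i')<1$, such that the complement of $\bigcup\overline{G_i'}$ is connected. After a slight dilation of the whole configuration, $1$ is not a Dirichlet eigenvalue of any $G_i'$.

Solve $\Delta v+v=0$ in $G_i'$ with $v=-1$ on the boundary. If $\varphi\ge0$ is a ground state of $G_i'$, Green's formula gives
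\[
(1-\Lambda(G_i'))\int v\varphi=\int_{\partial G_i'}|\nabla\varphi|>0.
\]
So $v$ is positive somewhere in $G_i'$. Let $K_i$ be $G_i'$ with a thin boundary collar removed.
\end{proof}

\subsection{Producing one eigenfunction}

Let $Q_0=(0,1)^d$.

\begin{prop}\label{prop:step}
Let $\Omega\supset Q_0$ be a bounded domain. Let $R$ be an open cube with an open face $F\subset\partial Q_0$, such that $\overline R\cap\overline\Omega=\overline F$. For every $\eps>0$ there are arbitrarily large $\lambda$ with the following property. Some domain $\Omega'$ with
\[
\Omega\subset\Omega'\subset\Omega\cup F\cup R
\]
has a simple Dirichlet eigenvalue in $(\lambda^2-1,\lambda^2+1)$, with an eigenfunction that has at least $(p_d-2\eps)\lambda^d$ islands in $Q_0$.
\end{prop}

\begin{proof}
\emph{The solution in the cube.} Cut $R$ into two halves by an open cross-section $W$ parallel to $F$. Let $R_0$ be the half adjacent to $F$ and $R_1$ the other half, and put $U=\Omega\cup F\cup R_0$. Take $\lambda$ large, with $\lambda^2$ not a Dirichlet eigenvalue of $U$.

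Fill $Q_0$, up to a thin boundary layer, with copies of the cube of Lemma \ref{lem:pattern} scaled by $1/\lambda$. The corresponding copies of $K$ have connected complement in $U$. Proposition \ref{prop:runge} gives a solution $v$ in $U$, with data $g=g_+-g_-$ on $W$, that has at least $(p_d-2\eps)\lambda^d$ islands in $Q_0$.

\emph{The two rooms.} Choose smooth domains $G_+,G_-\subset R_1$ with disjoint closures and $\Lambda(G_\pm)<\lambda^2$, such that $\partial G_\pm$ contains a neighborhood of $\supp g_\pm$ in $W$. Each may be taken to be a ball with thin tubes leading to the bumps of the appropriate sign. The tubes can be kept disjoint because $d\ge3$.

Let $\varphi_\pm>0$ be the ground state of $G_\pm$, and let $h_\pm$ be harmonic in $G_\pm$ with boundary values $g_\pm$. On the domain $O:=U\cup\{g\ne0\}\cup G_+\cup G_-$, define $f\in H_0^1(O)$ by
\[
f:=v\ \text{ in }U,\qquad f:=\pm(h_\pm+T\varphi_\pm)\ \text{ in }G_\pm,
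\]
where $T$ is large. In $G_\pm$ we have $(\Delta+\lambda^2)f=Vf$, with
\[
V=\frac{\lambda^2h_\pm+(\lambda^2-\Lambda(G_\pm))T\varphi_\pm}{h_\pm+T\varphi_\pm}\in\bigl[\lambda^2-\Lambda(G_\pm),\ \lambda^2\bigr].
\]
Put $V=0$ in $U$. Let $J$ be the jump of the normal derivative of $f$ as we cross $\{g\ne0\}$ from $U$ into a room. It is bounded. By Hopf's lemma for $\varphi_\pm$, it has the same sign as $g$ once $T$ is large enough. Hence
\[
\mu:=V\dd x+\frac Jg\,\mathcal H^{d-1}\big|_{\{g\ne0\}}
\]
is a positive Radon measure on $O$. We have $f\in L^2(\mu)$ and $(-\Delta+\mu)f=\lambda^2f$.

\emph{Making the eigenvalue simple.} Take a nonzero $\eta\ge0$ in $C_c^\infty(G_+)$. For small $s$, replace $f$ by $f_s=f+s\eta$, and replace $V$ in $G_+$ by $V_s=(\Delta+\lambda^2)f_s/f_s$. The new potential is still positive in $G_+$ and depends analytically on $s$. The function $f_s$ is an eigenfunction with eigenvalue $\lambda^2$, and it equals $v$ in $U$.

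At $s=0$, the derivative of the potential is $\dot V=(\Delta+\lambda^2-V)\eta/f$. For $u$ in the unperturbed eigenspace of $\lambda^2$, integration by parts gives
\begin{equation}\label{eq:splitting}
\int\dot Vu^2=\int\eta\,(\Delta+\lambda^2-V)\frac{u^2}f=2\int\eta f\,\Bigl|\nabla\frac uf\Bigr|^2.
\end{equation}
Suppose this vanishes. Then $u-cf$ vanishes on an open subset of $G_+$ for some constant $c$, and hence on $G_+$ by unique continuation. Its trace on $\{g>0\}$ is zero, so its normal derivative does not jump there. Therefore it vanishes in $U$ and, by the same reasoning, in $G_-$.

Thus the nonnegative form (\ref{eq:splitting}) has a one-dimensional kernel. By first-order perturbation theory, $\lambda^2$ is a simple eigenvalue for small $s\ne0$.

\emph{Removing the potential.} Fix such an $s$ and apply Proposition \ref{prop:holes}. The measure is supported in $\overline{R_1}$, so $\Omega\subset O_n$ for large $n$. Removing finitely many disjoint closed balls leaves $O$ connected. The domains $O_n$ have simple eigenvalues tending to $\lambda^2$, with eigenfunctions tending to $f_s$ in $L^2$. By interior estimates, the convergence is locally uniform in $Q_0$. We take $\Omega'=O_n$ with $n$ large.
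\end{proof}

\subsection{Construction of the domain}

Fix $\eps>0$. Let $x_*$ be the center of a face of $Q_0$, and let $r_0<\frac14$ satisfy $|B(x_*,r_0)|<\eps$. Starting from $\Omega_0=Q_0$, we construct domains $\Omega_n$ and decreasing radii $r_n$ inductively.

At step $n$, attach to that face a cube $R$ whose closure lies in $B(x_*,r_{n-1})\setminus\{x_*\}$. Apply Proposition \ref{prop:step} to $\Omega_{n-1}$, with some $\lambda=L_n\ge n$, and call the result $\Omega_n$. Then choose $r_n$ so small that:
\begin{itemize}
\item $B(x_*,r_n)$ is disjoint from $\overline R$;
\item every domain between $\Omega_n$ and $\Omega_n\cup B(x_*,r_n)$ has a simple eigenvalue in $(L_n^2-1,L_n^2+1)$, with an eigenfunction that has at least $(p_d-2\eps)L_n^d$ islands.
\end{itemize}
The second requirement can be met because a point has zero capacity. Indeed, the resolvent of $\Omega_n\cup B(x_*,r)$ tends in norm to that of $\Omega_n$ as $r\to0$, and the resolvent of any intermediate domain lies between the two.

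The domain $\Omega=\bigcup_n\Omega_n$ has volume at most $1+\eps$, and it lies between $\Omega_n$ and $\Omega_n\cup B(x_*,r_n)$ for every $n$. By Weyl's law,
\[
\Pl(\Omega)\ge\frac{(2\pi)^d}{\omega_d}\cdot\frac{p_d-2\eps}{1+\eps}.
\]
Letting $\eps\to0$ proves the first part of the theorem. The eigenvalues used are simple, so the lower bound holds for every choice of basis. \qed

\appendix

\section{Additional proofs}\label{sec:appendix}

\subsection{Differentiability of potentials -- Lemma \ref{lem:potential}}

For real $x$ and nonreal $z$, the number $\log|x-z|$ is the Poisson integral of $\log|x-t|$ at $z$. So we may assume that $\sigma$ is a measure on $\R$ with $\int\log(2+|t|)\dd\sigma<\infty$.

At almost every point, the Hilbert transform of $\sigma$ exists as a principal value, and Lebesgue's differentiation theorem applies. Take such a point to be $0$. Subtract from $\sigma$ a suitable multiple of Lebesgue measure on $[-1,1]$, whose potential is smooth near $0$. We get a signed measure $\tau$ with $|\tau|([-r,r])=o(r)$, for which $c:=\mathrm{p.v.}\int t^{-1}\dd\tau$ exists.

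The increment of its potential between $0$ and $x$ is $\int\log|1-x/t|\dd\tau(t)$. For $|x|\le r$, the region $|t|>2r$ contributes
\[
-x\int_{|t|>2r}\frac{\dd\tau}t+O\left(r^2\int_{|t|>2r}\frac{\dd|\tau|}{t^2}\right)=-cx+o(r).
\]
The absolute value of the remaining contribution, averaged over $|x|\le r$, is
\[
\lesssim\int_{|t|\le2r}\log\frac{4r}{|t|}\dd|\tau|(t)=o(r).
\]
Chebyshev's inequality completes the proof. \qed

\subsection{Estimates for the partition constant -- second part of Theorem \ref{thm:space}}

The bound $\gamma_d^*\le\gamma_d$ is the Faber--Krahn inequality.

\paragraph{Comparison with boxes.}
A simply connected planar domain of conformal radius $r$ has $\Lambda\le j^2/r^2$ \cite{PS}. For the regular hexagon $H$ of side $1$, the Schwarz--Christoffel formula gives
\[
\frac1r=\int_0^1(1-t^6)^{-1/3}\dd t=\frac{\Gamma(1/6)\Gamma(2/3)}{6\,\Gamma(5/6)}=1.1129\ldots.
\]
Hence $\Lambda(H)|H|<18.62$. For a square the corresponding product is $2\pi^2>1.06\cdot18.62$.

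The constant $\beta_d$ corresponds to the tiling by cubes of side $\pi\sqrt d$. Write the cube as a product of $\lfloor d/2\rfloor$ squares and, if $d$ is odd, an interval. Replace each square by a hexagon with the same first eigenvalue. The resulting cell tiles $\R^d$, and so $\gamma_d^*\ge1.06^{\lfloor d/2\rfloor}\beta_d$.

\paragraph{Comparison with Pleijel's bound.}
We use a random packing, in the spirit of \cite{KORW}. Let $B$ be the ball with $\Lambda(B)=1$. Let $\varphi\ge0$ be its ground state, extended by zero, with $\|\varphi\|_2=\|\nabla\varphi\|_2=1$. Put $\rho=1/(8d)$, and let $\{x_i\}$ be a Poisson process of intensity $\rho/|B|$. The open cells
\[
\Bigl\{x:\varphi(x-x_i)>\sum_{l\ne i}\varphi(x-x_l)\Bigr\}\subset x_i+B
\]
are disjoint. The cell of a point added at the origin is $G=\{\varphi>\Psi\}$, where $\Psi=\sum_l\varphi(\cdot-x_l)$. At each $x$,
\[
\mathbb P\{\Psi(x)>0\}\le\rho,\qquad\mathbb E|\nabla\Psi(x)|^2=\rho/|B|.
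\]
Let $h=\min\{\varphi,\Psi\}\in H_0^1(B)$ and $u=\varphi-h\in H_0^1(G)$. Then
\[
\mathbb E\|\nabla h\|_2^2\le2\rho,\qquad\mathbb E\bigl(1-\|u\|_2^2\bigr)\le\rho.
\]
Since $\varphi$ is an eigenfunction of $B$ with eigenvalue $1$,
\[
\|\nabla u\|_2^2-\|u\|_2^2=\|\nabla h\|_2^2-\|h\|_2^2\le\|\nabla h\|_2^2.
\]
By Markov's inequality, with probability at least $\frac12$,
\[
\Lambda(G)\le1+\frac{8\rho}{1-4\rho}<1+\frac2d.
\]
By the Mecke formula, the expected number of such cells per unit volume is at least $\rho/(2|B|)$. Restricting to a large cube and dilating by $\sqrt{1+2/d}$, we obtain
\[
p_d\ge\frac{\rho}{2|B|}\Bigl(1+\frac2d\Bigr)^{-d/2}\ge\frac1{16\e\,d\,|B|}.
\]
Since $\gamma_d=(2\pi)^d/(\omega_d|B|)$ and $16\e<44$, this gives $\gamma_d^*\ge\gamma_d/(44d)$. \qed

\end{document}
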